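\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

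\title[Global stability of the pluriclosed flow]{Global stability of the pluriclosed flow on Bismut flat manifolds and Hopf surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every compact Bismut flat manifold, whatever its fundamental group, we prove that the pluriclosed flow converges exponentially fast from any initial metric to a Bismut flat metric, which is determined up to automorphisms by the initial Aeppli class. We then treat backgrounds which are not flat. We show that the flow exists for all time on every Hopf surface, and that on those of class $1$ it converges exponentially fast, modulo automorphisms, to an explicit steady soliton. This confirms a conjecture of Streets for surfaces of class $1$, with no symmetry assumed on the initial metric.
\end{abstract}

\maketitle

\section{Introduction}

A Hermitian manifold $(M,J,g)$ is K\"ahler when its fundamental form $\omega=g(J\cdot,\cdot)$ is closed. Many compact complex manifolds carry no K\"ahler metric. One would still like to single out a best Hermitian metric on them, and to reach it from an arbitrary one by a canonical deformation.

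A natural setting for this problem is given by the {\em Bismut connection} \cite{Bi}, the unique connection with skew-symmetric torsion for which $g$ and $J$ are parallel. Its torsion is a closed $3$-form exactly when $\p\pb\omega=0$, and such metrics are called {\em pluriclosed}. Streets and Tian \cite{ST10} proposed to deform them by the {\em pluriclosed flow}
\[
\frac{\p}{\p t}\omega=-\left(Ric^B(\omega)\right)^{1,1},\qquad \omega(0)=\omega_0,
\]
where $Ric^B$ is the Ricci form of the Bismut connection. Pluriclosed metrics with $Ric^B=0$ are called {\em Bismut Hermitian Einstein}. They are fixed by the flow, and they include the {\em Bismut flat} metrics. More generally, a {\em steady soliton} is a pluriclosed metric which the flow moves by a one-parameter group of biholomorphisms.

The behaviour of the flow for arbitrary initial data is understood on few manifolds. The K\"ahler manifolds are treated by Streets in \cite{St26}, and long-time existence on certain fibrations is proved in \cite{FSV}. For Bismut flat manifolds, Garcia-Fernandez, Jordan and Streets \cite{GJS} proved convergence when $[\p\omega_0]\in H^{2,1}_{\pb}(M)$ is the class of a Bismut flat metric. Barbaro \cite{Ba} removed this hypothesis when $\pi_1(M)$ is finite, and left the general case open. Lauret \cite{La} recently removed it when $M$ is a compact Lie group with a left-invariant complex structure. A compact Bismut flat manifold, however, need not have any homogeneous finite cover (Example \ref{ex}). Our first result covers all of them, gives a rate of convergence, and identifies the limit.

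\begin{theo*}[Theorem \ref{th: flat}]
Let $(M,J)$ be a compact complex manifold admitting a Bismut flat metric. For any pluriclosed metric $\omega_0$, the pluriclosed flow exists on $[0,\infty)$ and converges exponentially fast to a Bismut flat metric in the Aeppli class of $\omega_0$. Up to the action of $\Aut_0(M,J)$, this class contains only one Bismut flat metric.
\end{theo*}

Our main concern is to go beyond flat limits. The first case to consider is that of the {\em Hopf surfaces}, the compact quotients of $\C^2\setminus\{0\}\cong\mathrm{SU}(2)\times\R$. Their universal cover is Bismut flat, but in general the deck transformations are not isometries. Up to a finite cover, the deck group is generated by
\[
\gamma(z_1,z_2)=(\alpha z_1+\mu z_2^m,\ \beta z_2),\qquad 0<|\alpha|\le|\beta|<1,\quad \mu(\alpha-\beta^m)=0 .
\]
The surface is of {\em class $1$} if $\mu=0$, and of {\em class $0$} otherwise. Streets constructed a steady soliton on every Hopf surface of class $1$ \cite{St19}. He conjectured that the flow exists for all time on Hopf surfaces and that these solitons attract every solution \cite[Conjecture 7.6]{St20}. Convergence was known for locally homogeneous data \cite{Bol}, for generalized K\"ahler data with maximal symmetry \cite{SU}, and for arbitrary data in the Bismut flat case $\mu=0$, $|\alpha|=|\beta|$ \cite{GJS}. On the other Hopf surfaces, to our knowledge, even long-time existence was open.

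Set $a=-\log|\alpha|^2$ and $b=-\log|\beta|^2$. As in Gauduchon--Ornea \cite{GO}, define a function $U$ on $\C^2\setminus\{0\}$ by $|z_1|^2e^{-aU}+|z_2|^2e^{-bU}=1$. Then put
\begin{equation}\label{eq: soliton}
g_{a,b}=\frac{a^{-1}e^{-aU}|dz_1|^2+b^{-1}e^{-bU}|dz_2|^2}{a|z_1|^2e^{-aU}+b|z_2|^2e^{-bU}} .
\end{equation}

\begin{theo*}[Theorems \ref{th: immortal} and \ref{th: hopf}]
Let $\omega_0$ be any pluriclosed metric on a Hopf surface. Then the pluriclosed flow exists on $[0,\infty)$. If the surface is of class $1$, there is $\kappa>0$ such that, in suitable coordinates, the pull-back of $g(t)$ by the automorphism $z\mapsto e^{-abt/(2\kappa)}z$ converges exponentially fast to the steady soliton $\kappa g_{a,b}$.
\end{theo*}

The starting point is the observation of \cite{GJS} that the pluriclosed flow induces a Hermitian Yang--Mills flow on an auxiliary holomorphic bundle. There the evolving bundle metric is compared with a fixed flat one, and no such metric is available here. Instead we build a comparison metric which moves with the flow, out of a single multivalued solution $u$ of the heat equation. This determines $g(t)$ in terms of $u$ up to uniform equivalence, so that the a priori estimates become a scalar problem. It remains to prevent the surface from developing a long neck. We do so with a maximum principle for pairs of points, in the spirit of the doubling of variables for scalar equations (see e.g.\ \cite{AC}).

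Zhang and Zhou \cite{ZZ} proved that the Hopf surfaces of class $1$ are the only non-K\"ahler compact surfaces with a steady soliton. Together with \cite{St26}, our theorem therefore shows that in complex dimension two {\em the flow converges from every initial metric, modulo automorphisms, as soon as one steady soliton exists} (Corollary \ref{cor: surfaces}). On surfaces of class $0$, where no soliton exists, we do not determine the behaviour as $t\to\infty$.

\medskip

Section \ref{sec: quotients} recalls the structure of the manifolds involved. Section \ref{sec: cohomology} describes the Aeppli classes of pluriclosed metrics on Bismut flat manifolds, and Section \ref{sec: adapted} collects the parabolic estimates. The two theorems are proved in Sections \ref{sec: flat} and \ref{sec: hopf}. Section \ref{sec: BHE} draws the consequences for Bismut Hermitian Einstein metrics and solitons.

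Manifolds are connected. Exponential convergence means that for some $\delta>0$ every $C^k$ norm of the difference is $O(e^{-\delta t})$. The letters $c,C,\delta$ denote positive constants, independent of $t$, which may change from line to line.

\section{Compact quotients of Samelson spaces}\label{sec: quotients}

\subsection{Bismut flat manifolds}
A {\em Samelson space} is a simply-connected Lie group with a bi-invariant metric and a compatible left-invariant complex structure. It has the form $\widehat G=G\times\R^k$ with $G$ compact semisimple, possibly trivial. It is pluriclosed and Bismut flat \cite{AI}: the left-invariant vector fields are parallel for the Bismut connection, and the right-invariant ones are parallel for the metric connection with opposite torsion.

\begin{theo}[Theorem 1 of \cite{WYZ}]\label{th: WYZ}
A compact Bismut flat manifold $M$ has a finite cover of the form $\widehat G/\Gamma$, where $\widehat G=G\times\R^k$ is a Samelson space and a lattice $\Gamma\subset\R^k$ acts by holomorphic isometries $(x,y)\mapsto(\varrho(\gamma)x,y+\gamma)$, for a homomorphism $\varrho$ from $\Gamma$ to the isometry group of $G$.
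\end{theo}

By \cite{Sa,Pi} there is a maximal torus $T\subset G$ with the following properties. Write $\fg=\ft\oplus\fm$ orthogonally and put $\fa=\ft\oplus\R^k$. Then $J$ preserves $\fa$ and $\fm$, and $\fm^{1,0}$ is the sum of the positive root spaces. Hence $A=T\times\R^k$ is a complex Lie group, which acts on $\widehat G$ on the right by holomorphic isometries. The quotient is the flag manifold $F=G/T$, and $\widehat G\to F$ is a holomorphic principal $A$-bundle.

\begin{lem}\label{lem: good}
After passing to a subgroup of finite index, $\Gamma$ is normal in $\pi_1(M)$, and each $\gamma\in\Gamma$ is the composition of the left translation by some $l_\gamma\in G$ with a right translation by an element of $A$.
\end{lem}
\begin{proof}
We can assume that $\Gamma$ is normal and that $\varrho(\Gamma)$ lies in the identity component of the compact isometry group of $G$. Then $\varrho(\gamma)x=l_\gamma xr_\gamma$ with $l_\gamma,r_\gamma\in G$. The right translation by $r_\gamma$ is holomorphic, so $\Ad(r_\gamma)$ preserves $\fa^{1,0}\oplus\fm^{1,0}$ and its derived algebra $\fm^{1,0}$. The normalizer of $\fm^{1,0}$ in $G$ is $T$.
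\end{proof}

We then call $M'=\widehat G/\Gamma$ a {\em good cover} of $M$. The action of $A$ descends to $M'$, and so does every left-invariant tensor which is also $A$-invariant.

\subsection{Hopf surfaces}\label{subsec: hopf}
Let $W=\C^2\setminus\{0\}$ and let $W/\Pi$ be a Hopf surface. By Kodaira \cite[Theorem 30]{Ko}, in suitable coordinates $\Pi$ has a subgroup of finite index generated by a map $\gamma$ as in the Introduction. The {\em primary} Hopf surface $W/\langle\gamma\rangle$ has $b_2=0$ and $h^{2,1}=h^{0,1}=1$. Note that $a\ge b>0$, and that $a=mb$ if $\mu\neq0$. Therefore
\[
Z=az_1\frac{\p}{\p z_1}+bz_2\frac{\p}{\p z_2}
\]
descends to a nowhere vanishing holomorphic vector field on $W/\langle\gamma\rangle$.

For class $1$ we may and will assume that all of $\Pi$ acts linearly, so that the homotheties of $\C^2$ descend to $W/\Pi$. Indeed, by Hartogs' theorem each $f\in\Pi$ extends to an automorphism of $\C^2$ fixing $0$. The average $\Theta$ of the maps $(d_0f)^{-1}\circ f$ over the finite set $\langle\gamma\rangle\backslash\Pi$ satisfies $\Theta\circ f=d_0f\circ\Theta$ for all $f\in\Pi$. Since $d_0\Theta$ is the identity and $\Theta$ commutes with the contraction $\gamma$, it is an automorphism of $\C^2$.

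\section{Cohomology of Bismut flat manifolds}\label{sec: cohomology}

Two pluriclosed metrics define the same class in the Aeppli group $H^{1,1}_A$ when they differ by $\p\bar\eta+\pb\eta$ for a $(1,0)$-form $\eta$. The next result is due to Barbaro \cite{Ba} for semisimple groups and to Lauret \cite{La} for compact Lie groups. The use of the quadratic relations in $H^*(F)$ comes from \cite{Ba}, and the metrics $g_P$ below appear in \cite[Example 4.1]{Ba} and \cite{La}. The two averaging steps are what allows us to do without homogeneity.

\begin{theo}\label{th: aeppli}
On a good cover $M'$, every pluriclosed metric $\omega$ is Aeppli cohomologous to a Bismut flat metric.
\end{theo}
\begin{proof}
The closure $\bar A$ of the image of $A$ in the isometry group of $M'$ is a compact torus, and it acts on the finite-dimensional space $H^{1,1}_A(M')$. For $X\in\fa$, the field $Y=X-\ii JX$ is holomorphic. Thus $\mathcal L_Y=\p\iota_Y+\iota_Y\p$, $\mathcal L_{\bar Y}=\pb\iota_{\bar Y}+\iota_{\bar Y}\pb$, and $\p$ anticommutes with $\iota_{\bar Y}$. For a $\p\pb$-closed form $\sigma$, modulo the images of $\p$ and $\pb$, we get
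\[
(\mathcal L_X^2+\mathcal L_{JX}^2)\sigma=\mathcal L_Y\mathcal L_{\bar Y}\sigma=-\iota_Y\iota_{\bar Y}\p\pb\sigma=0 .
\]
The operators $\mathcal L_X$ and $\mathcal L_{JX}$ are skew-adjoint for an $\bar A$-invariant inner product on $H^{1,1}_A(M')$, so both vanish there. Hence $\bar A$ acts trivially in cohomology, and by averaging we may assume that $\omega$ is $A$-invariant.

We now work on $\widehat G$, and write $\equiv$ for equality modulo forms $\p\bar\eta+\pb\eta$ with $\eta$ an $A$-invariant $(1,0)$-form. Let $\theta^1,\dots,\theta^r$ be a basis of the left-invariant $(1,0)$-forms which vanish on $\fm$. They are $A$-invariant, and the $\Omega^i=d\theta^i$ are closed $(1,1)$-forms on $F$. We can write
\[
\omega=\ii P_{i\bar j}\,\theta^i\wedge\bar\theta^j+\theta^i\wedge\nu_i+\bar\theta^i\wedge\bar\nu_i+\omega_F ,
\]
with functions $P_{i\bar j}$, $(0,1)$-forms $\nu_i$ and a $(1,1)$-form $\omega_F$ on $F$. The coefficient of $\theta^i\wedge\bar\theta^j$ in $\p\pb\omega=0$ gives $\p\pb P_{i\bar j}=0$. So the $P_{i\bar j}$ are constant, and the metric restricts on all fibres to one inner product $P$ on $\fa$. The coefficient of $\theta^i$ then gives $\p\pb\nu_i=0$. As $F$ is K\"ahler with $H^{0,1}(F)=0$, we have $\nu_i=\pb f_i$, whence $\theta^i\wedge\nu_i=f_i\Omega^i-\pb(f_i\theta^i)$. Therefore
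\begin{equation}\label{eq: normal form}
\omega\equiv\ii P_{i\bar j}\,\theta^i\wedge\bar\theta^j+\omega_F'
\end{equation}
for a real $(1,1)$-form $\omega'_F$ on $F$.

Applying $\p\pb$, we see that $P_{i\bar j}\,\Omega^i\wedge\bar\Omega^j$ is exact on $F$. Up to a factor, this is the Chern--Weil form of the quadratic polynomial $P|_\ft$ for the $T$-bundle $G\to F$. By Borel's description of $H^*(G/T)$ \cite{Bo}, $P|_\ft$ is invariant under the Weyl group. Hence it is the restriction of an $\Ad$-invariant form $B$ on $\fg$, which is positive definite because $P$ is. Let $g_P$ be the left-invariant metric $P\oplus B|_\fm$. It is Hermitian and $A$-invariant, so it descends to $M'$.

We claim that $g_P$ is Bismut flat. The $P$-orthogonal complement of $\ft$ in $\fa$ is the graph of a linear map $\ell:\R^k\to\ft$. Consider the diffeomorphism $\Psi(x,y)=(x\exp(\ell y),y)$ of $\widehat G$. In the left trivialization, $d\Psi$ acts on $\fm$ by $\Ad(\exp(-\ell y))$, which preserves $J$ and $B$. It acts on $\fa$ by the constant map $(X,Y)\mapsto(X+\ell Y,Y)$. So $\Psi^*J$ is left-invariant, and $\Psi^*g_P$ is the product of $B$ with a flat metric. They form a Samelson space, which proves the claim.

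Let $\omega_P$ be the fundamental form of $g_P$. By \eqref{eq: normal form}, $\omega-\omega_P\equiv\sigma$ for a real $\p\pb$-closed form $\sigma$ on $F$. By the $\p\pb$-lemma and \cite{Bo}, $H_A^{1,1}(F)$ is spanned by the forms $d\xi$ with $\xi\in\ft^*$, and on $\widehat G$ we have $d\xi=\pb\xi^{1,0}+\p\xi^{0,1}\equiv0$. Thus $\omega-\omega_P=\p\bar\eta+\pb\eta$ with $\eta$ invariant under $A$.

Finally, $\omega$ is invariant under $A$ and $\Gamma$, hence under the left translations $l_\gamma$ of Lemma \ref{lem: good}, and so is $\omega_P$. We may therefore average $\eta$ over the compact closure of the subgroup of $G$ generated by the $l_\gamma$. The average is $\Gamma$-invariant and descends to $M'$.
\end{proof}

\begin{prop}\label{prop: unique}
Let $g_1,g_2$ be Bismut flat metrics on a compact complex manifold $(M,J)$ with the same Aeppli class. Then $g_1=\varphi^*g_2$ for some $\varphi\in\Aut_0(M,J)$.
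\end{prop}
\begin{proof}
Choose a cover $M'$ which is good for both metrics. The universal cover $\widetilde M$ has two Samelson structures. For $i=1,2$, let $\fg_i$ and $\fa_i$ be the Lie algebras of vector fields generating the left action of $G_i$ and the right action of $A_i$.

Each $\fa_i$ is a complex subalgebra generating a relatively compact subgroup of the complex Lie group $\Aut(M')$. By Liouville's theorem, applied to the adjoint action, it commutes with all holomorphic vector fields on $M'$. In particular some Hermitian metric on $M'$ is invariant under both $A_1$ and $A_2$. So any $X\in\fa_2$ projects to a holomorphic field $X'$ on $F_1=\widetilde M/A_1$ such that $X'$ and $JX'$ are both Killing for the quotient metric. Since $\chi(F_1)>0$, $X'$ has a zero. Its linearization $L$ there vanishes, because $L$ and $\ii L$ are both skew-Hermitian. Hence $X'=0$. Thus $X$ is a combination of elements of $\fa_1$ whose coefficients are holomorphic functions on $F_1$, that is, constants. By symmetry $\fa_1=\fa_2=:\fa$, and $F_1=F_2=:F$.

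The two metrics agree on $\fa$. Indeed, for $Y\in\fa^{1,0}$ the constant $(\omega_1-\omega_2)(Y,\bar Y)$ has the form $Y(\bar\eta(\bar Y))-\bar Y(\eta(Y))$, which integrates to zero against the volume form of $g_1$ on $M'$.

Let $\fl$ be the Lie algebra of holomorphic vector fields on $\widetilde M$ commuting with $\fa$. The projection $\fl\to\mathfrak{aut}(F)$ has kernel $\fa$, and $\mathfrak{aut}(F)\cong\fg_i^\C$ by \cite{De}. Therefore
\begin{equation}\label{eq: l}
\fl=(\fg_i\oplus J\fg_i)\oplus\fa ,
\end{equation}
and $\fg_1,\fg_2$ are compact real forms of $[\fl,\fl]$. By the Cartan decomposition there is a unique $X\in J\fg_1$ with $e^{\ad X}\fg_1=\fg_2$. Each $\fg_i$ is preserved by $\pi_1(M)$, being the derived algebra of the fields parallel for the connection with opposite torsion. By uniqueness $X$ descends to $M$. Transporting $g_2$ by the flow of $X$, which does not change $g_2|_\fa$, we may assume that $\fg_1=\fg_2=:\fg$.

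Fix a point of $\widetilde M$ and view $\fg$ and $\fa$ as subspaces of its tangent space. Their intersection $\ft$ is a maximal abelian subalgebra of $\fg$. Both metrics restrict to $\ad$-invariant forms on $\fg$, and both make $[\ft,\fg]$ orthogonal to $\fa$. They agree on $\fa\supset\ft$, hence on $\fg$, hence on the whole tangent space.
\end{proof}

\begin{ex}\label{ex}
Let $M$ be the quotient of a Samelson space $\mathrm{SU}(4)\times\R$ by $(x,y)\mapsto(lx,y+1)$, where $l$ generates a dense subgroup of $T$. By the previous proof, a holomorphic vector field on a finite cover of $M$ lies in \eqref{eq: l}. It is also fixed by a power of $\Ad(l)$, so it lies in $\ft^\C\oplus\fa$. This space has complex dimension $5$, while $\dim_\C M=8$. Hence no finite cover of $M$ is homogeneous, and the stability theorems of \cite{Ba,La} do not apply to $M$.
\end{ex}

\section{Bundle metrics along the flow}\label{sec: adapted}

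In holomorphic coordinates write $\omega=\ii g_{i\bar j}dz^i\wedge d\bar z^j$, and set
\[
T_{ij\bar k}=\p_ig_{j\bar k}-\p_jg_{i\bar k},\qquad \vartheta_i=g^{p\bar q}T_{ip\bar q},\qquad Q_{i\bar j}=g^{k\bar l}g^{p\bar q}T_{ik\bar q}\overline{T_{jl\bar p}} .
\]
Let $H$ be a Hermitian metric on a holomorphic vector bundle $E$. In a holomorphic frame its Chern connection $\nabla$ has matrices $\Upsilon_i=H^{-1}\p_iH$, and its mean curvature is $S^H=-g^{i\bar j}\p_{\bar j}\Upsilon_i$. Let $S_{i\bar j}$ be the tensor corresponding to $S^g$. By \cite{ST10}, on a compact manifold the pluriclosed flow has a unique maximal solution, and the equation can be written in the two forms
\begin{equation}\label{eq: PCF}
\p_tg_{i\bar j}=\p_i\p_{\bar j}\log\det g-\p_{\bar j}\vartheta_i-\p_i\overline{\vartheta_j}=-S_{i\bar j}+Q_{i\bar j}.
\end{equation}
From now on $g(t)$ is a solution, and $\square=\p_t-g^{i\bar j}\p_i\p_{\bar j}$.

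\begin{defi}
A family of Hermitian metrics $H(t)$ on $E$ is {\em adapted} if $H^{-1}\p_tH=-S^H$.
\end{defi}

This is Donaldson's heat flow \cite{Do} over the moving metric $g(t)$. Sums, duals and tensor products of adapted metrics are adapted. In rank one the condition reads $\square\log H=0$. The next two lemmas are the Schwarz lemma and the Calabi-type estimate of \cite{St16,JS,GJS}. We prove them because we need them for arbitrary adapted metrics.

\begin{lem}\label{lem: bochner}
Let $H$ be adapted.
\begin{enumerate}
\item If a section $\sigma(t)$ of $E$ solves
\begin{equation}\label{eq: heat}
\p_t\sigma=g^{i\bar j}\nabla_i\nabla_{\bar j}\sigma ,
\end{equation}
then $\square|\sigma|^2=-|\nabla^{1,0}\sigma|^2-|\pb\sigma|^2$. Every holomorphic section of $E$ solves \eqref{eq: heat}, and its metric dual solves \eqref{eq: heat} on $E^*$.
\item If $h$ is another adapted metric on $E$, then $\square(\tr_hH+\tr_Hh)\le0$. On a compact manifold, $H(t)$ and $h(t)$ are thus equivalent uniformly in $t$.
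\item In any holomorphic frame, $\square|\Upsilon|^2_{g,H}\le0$. In particular, a real solution of $\square u=0$ satisfies $\square|\p u|^2\le0$.
\end{enumerate}
\end{lem}
\begin{proof}
For any evolving metric and any section, the identity $g^{i\bar j}[\nabla_i,\nabla_{\bar j}]=S^H$ gives
\begin{equation}\label{eq: bochner}
\square|\sigma|^2=-|\nabla^{1,0}\sigma|^2-|\pb\sigma|^2+2\re\langle\p_t\sigma-g^{i\bar j}\nabla_i\nabla_{\bar j}\sigma,\sigma\rangle+\langle(H^{-1}\p_tH+S^H)\sigma,\sigma\rangle .
\end{equation}
If $s$ is holomorphic, its dual satisfies $\nabla_is^*=0$, so $g^{i\bar j}\nabla_i\nabla_{\bar j}s^*=-s^*\circ S^H=\p_ts^*$. This proves (1). Part (2) is (1) for the identity maps between $(E,h)$ and $(E,H)$.

For (3), the Bianchi identity gives, with $T_{ip}^r=g^{r\bar s}T_{ip\bar s}$,
\[
\p_t\Upsilon_i=-\nabla_iS^H=g^{p\bar q}\nabla_i\nabla_{\bar q}\Upsilon_p=g^{p\bar q}\left(\nabla_p\nabla_{\bar q}\Upsilon_i-T_{ip}^r\nabla_{\bar q}\Upsilon_r\right).
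\]
We apply \eqref{eq: bochner} to $\Upsilon$, as a local section of $T^{*1,0}\otimes\operatorname{End}E$. By \eqref{eq: PCF} the last term is $-\sum_{p,r}|\sum_i\overline{T^r_{ip}}\Upsilon_i|^2$ in a unitary frame. It completes a square:
\[
\square|\Upsilon|^2=-|\nabla^{1,0}\Upsilon|^2-\sum_{p,r}\Big|\nabla_{\bar p}\Upsilon_r+\sum_i\overline{T^r_{ip}}\,\Upsilon_i\Big|^2 .
\]
The last assertion is the case $H=e^u$.
\end{proof}

\begin{lem}\label{lem: regularity}
Let $H$ be adapted on $B\times[0,\tau]$, where $B$ is a closed coordinate ball, and let $\Lambda^{-1}\le H\le\Lambda$ in a holomorphic frame. Suppose that $g=\mathcal F(z,H)$ for a smooth map $\mathcal F$ with positive definite values, defined for $z\in B$ and all positive matrices $H$. Then each derivative of $H$ is bounded on $\frac12B\times[\tau/2,\tau]$ in terms of $B,\tau,\Lambda,\mathcal F$.
\end{lem}
\begin{proof}
The function $P=\tr H$ satisfies $|\p P|\le C|\Upsilon|$, and $\square P\le-c|\Upsilon|^2$ by Lemma \ref{lem: bochner}(1). Let $\chi\ge0$ be a cut-off function vanishing near the parabolic boundary, and let $K$ be a large constant. At a maximum point of $\chi^2|\Upsilon|^2+KP$ where $\chi>0$, we have $\chi^2\p|\Upsilon|^2=-|\Upsilon|^2\p\chi^2-K\p P$. With Lemma \ref{lem: bochner}(3), this gives at that point
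\[
0\le|\Upsilon|^2\,\square\chi^2-2\re\langle\p\chi^2,\p|\Upsilon|^2\rangle-cK|\Upsilon|^2\le(C-cK)|\Upsilon|^2+CK\chi^{-1}|\Upsilon| .
\]
Hence $\chi|\Upsilon|\le C$ there, and then everywhere. The equation $\square H=-g^{i\bar j}(\p_{\bar j}H)H^{-1}(\p_iH)$ is now uniformly parabolic with locally bounded right-hand side. The Krylov--Safonov estimate gives a H\"older bound for $H$, and so for $g$. The $L^p$ and Schauder estimates \cite{Li} give the rest.
\end{proof}

\begin{lem}\label{lem: decay}
Let $M$ be compact and let $H$ be adapted on $[0,\infty)$. Suppose that for each integer $j\ge1$ there is a holomorphic automorphism $\Phi_j$ of $E$, covering a biholomorphism $\varphi_j$, such that the metrics $\varphi_j^*g(j+t)$ and $\Phi_j^*H(j+t)$ and their inverses are bounded in $C^\infty(M\times[0,1])$ uniformly in $j$. Then for every solution $\sigma$ of \eqref{eq: heat} there are holomorphic sections $s_j$ with
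\[
|\sigma(t)-s_j|\le Ce^{-\delta j}\qquad\text{for all }t\ge j .
\]
\end{lem}
\begin{proof}
Let $N_j$ be the minimum of $\sup_M|\sigma(j)-s|_{H(j)}$ over $s\in H^0(M,E)$, attained at $s_j$. By Lemma \ref{lem: bochner}(1), $|\sigma(t)-s_j|\le N_j$ for $t\ge j$. So $N_{j+1}\le N_j$, and it suffices to exclude that $N_{j+1}/N_j\to1$ along a subsequence.

In that case, by interior estimates, a further subsequence of $N_j^{-1}\Phi_j^*(\sigma(j+t)-s_j)$ converges smoothly on $M\times(0,1]$, together with the metrics. The limit $\sigma_\infty$ solves \eqref{eq: heat} and satisfies $|\sigma_\infty|\le1$. Moreover $\sup_M|\sigma_\infty(1)-s|\ge1$ for every holomorphic $s$. Taking $s=0$, the strong maximum principle gives $|\sigma_\infty|\equiv1$. Then $\pb\sigma_\infty=0$ by Lemma \ref{lem: bochner}(1), and $s=\sigma_\infty(1)$ gives a contradiction.
\end{proof}

\section{Global stability on Bismut flat manifolds}\label{sec: flat}

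Following \cite{Bi,GJS}, a pluriclosed metric $\omega$ defines a holomorphic extension $\mathcal Q_\omega$ of $T^{1,0}M$ by $T^{*1,0}M$. Up to isomorphism it depends only on $[\p\omega]\in H^{2,1}_{\pb}(M)$.

\begin{theo}[\cite{GJS}]\label{th: GJS}
Let $(M,J)$ be a compact complex manifold.
\begin{enumerate}
\item Along the pluriclosed flow starting at $\omega_0$, the bundle $\mathcal Q_{\omega_0}$ carries an adapted metric $\mathcal G(t)$ whose restriction to $T^{*1,0}M$ is $g(t)^{-1}$.
\item If $\omega_{BF}$ is Bismut flat, then $\mathcal Q_{\omega_{BF}}$ carries a flat Hermitian metric.
\item If moreover $[\p\omega_0]=[\p\omega_{BF}]$ in $H^{2,1}_{\pb}(M)$, then the flow starting at $\omega_0$ exists on $[0,\infty)$ and converges to a Bismut flat metric.
\end{enumerate}
\end{theo}

\begin{theo}\label{th: flat}
Let $(M,J)$ be a compact complex manifold admitting a Bismut flat metric. For any pluriclosed metric $\omega_0$, the pluriclosed flow exists on $[0,\infty)$ and converges exponentially fast to a Bismut flat metric in the Aeppli class of $\omega_0$. Up to the action of $\Aut_0(M,J)$, this class contains only one Bismut flat metric.
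\end{theo}
\begin{proof}
By uniqueness of solutions, existence and convergence can be checked on a good cover. There Theorem \ref{th: aeppli} gives $\omega_0=\omega_{BF}+\p\bar\eta+\pb\eta$ with $\omega_{BF}$ Bismut flat, so $[\p\omega_0]=[\p\omega_{BF}]$. By Theorem \ref{th: GJS}, the flow converges to a Bismut flat metric, and $\mathcal Q_{\omega_0}$ has a flat metric $h$.

The constant family $h$ is adapted. By Lemmas \ref{lem: bochner}(2) and \ref{lem: regularity}, $\mathcal G(t)$ and its inverse are bounded in $C^\infty$. The endomorphism $\sigma=h^{-1}\mathcal G$ is the metric dual of the identity $(\mathcal Q_{\omega_0},h)\to(\mathcal Q_{\omega_0},\mathcal G)$, so it solves \eqref{eq: heat}. By Lemma \ref{lem: decay} with $\Phi_j=\mathrm{id}$, it converges at an exponential rate in $C^0$, and by interpolation in every $C^k$. The same then holds for $g(t)$.

On $M$ the form $Ric^B(\omega(t))$ is exact, being cohomologous to the Ricci form of a flat connection. So the Aeppli class of $\omega(t)$ is constant, and it contains the limit. The last assertion is Proposition \ref{prop: unique}.
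\end{proof}

\section{Global stability on Hopf surfaces}\label{sec: hopf}

All the statements of this section can be checked on a finite cover. In the proofs, $M=W/\langle\gamma\rangle$ is therefore a primary Hopf surface, and $g(t)$, $t\in[0,t_*)$, is a maximal solution of the flow.

\subsection{Two adapted metrics}
We first replace the metric $\mathcal G$ of rank four by two metrics of rank two. The scalar equations in the proof are versions of the evolution equations for the volume form and the torsion potential in \cite{St16}, and $\psi$ is the dilaton of \cite{St23}.

\begin{prop}\label{prop: H}
There are adapted metrics $H_1,H_2$ on $T^{1,0}M$, defined on $[0,t_*)$, such that
\begin{equation}\label{eq: ratio}
g=\frac{H_1}{H_2(Z,Z)} .
\end{equation}
\end{prop}
\begin{proof}
We start by constructing $(1,0)$-forms $\xi(t)$ and a constant $k\in\C\setminus\{0\}$ with
\begin{equation}\label{eq: xi}
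\xi(Z)=k,\qquad \pb\xi=\ii\,\iota_Z\p\omega,\quad\text{that is,}\quad\p_{\bar q}\xi_j=Z^iT_{ij\bar q}.
\end{equation}
Take a smooth $(1,0)$-form $\xi'$ with $\xi'(Z)=1$, and put $\tau=\xi'\wedge\pb\xi'$. Then $\iota_Z\tau=\pb\xi'$. Since $\iota_Z$ anticommutes with $\pb$ and is injective on $(2,2)$-forms, $\pb\tau=0$. If $\tau=\pb\eta$, then $\xi'+\iota_Z\eta$ is a holomorphic $1$-form with value $1$ on $Z$. This is impossible, because its lift extends to $\C^2$ and $Z(0)=0$. So $\tau$ spans $H^{2,1}_{\pb}(M)$, and
\[
\ii\,\p\omega_0=k\tau+\pb\eta
\]
for a constant $k$ and a $(2,0)$-form $\eta$. If $k=0$, the real form $\omega_0+\ii\eta-\ii\bar\eta$ is closed with positive square, against $b_2=0$. We set $\xi(0)=k\xi'-\iota_Z\eta$ and
\[
\p_t\xi_j=-Z^i(\p_i\vartheta_j-\p_j\vartheta_i).
\]
By \eqref{eq: PCF}, $\p_tT_{ij\bar q}=-\p_{\bar q}(\p_i\vartheta_j-\p_j\vartheta_i)$. Hence \eqref{eq: xi} holds for all $t$.

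Choose local coordinates $\zeta^1,\zeta^2$ with $Z=\p/\p\zeta^1$, and put $D=\det g$. Then $\xi=k\,d\zeta^1+f\,d\zeta^2$ with $f_{\bar q}:=\p_{\bar q}f=T_{12\bar q}$. Consequently
\[
\vartheta_1=g^{2\bar q}f_{\bar q},\qquad\vartheta_2=-g^{1\bar q}f_{\bar q},\qquad Q=\mathsf q\,g\quad\text{with}\quad\mathsf q=D^{-1}|\pb f|^2 .
\]
In particular $\p_tf=\p_p(g^{p\bar q}f_{\bar q})$. Moreover $\p_pg^{p\bar q}=(\vartheta_p-\p_p\log D)g^{p\bar q}$, and $\vartheta_pg^{p\bar q}f_{\bar q}=-\vartheta_1\vartheta_2+\vartheta_2\vartheta_1=0$. Together with the trace of \eqref{eq: PCF}, this gives
\begin{equation}\label{eq: scalar}
\square f=-g^{p\bar q}(\p_p\log D)f_{\bar q},\qquad\square\log D=2\mathsf q .
\end{equation}
Let $\psi$ solve $\square\psi=\mathsf q$ on $M$ with $\psi(0)=0$, and define
\[
H_1=e^{-\psi}g,\qquad H_2(v,v)=|k|^{-2}e^{-\psi}\left(|\xi(v)|^2+|Z\wedge v|_g^2\right).
\]
Then \eqref{eq: ratio} holds, and $H_1^{-1}\p_tH_1+S^{H_1}=(\mathsf q-\square\psi)\,\mathrm{id}=0$.

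For $H_2$, consider any metric $H=A|e^1+fe^2|^2+B|e^2|^2$, where $e^1,e^2$ is a holomorphic coframe. Then
\[
H^{-1}dH=N^{-1}\begin{pmatrix}d\log A&df\\ \frac AB\,d\bar f&d\log B\end{pmatrix}N,\qquad N=\begin{pmatrix}1&f\\0&1\end{pmatrix}.
\]
Substituting this in $H^{-1}\p_tH=g^{p\bar q}\p_{\bar q}(H^{-1}\p_pH)$, we find that $H$ is adapted if and only if
\[
-\square\log A=\square\log B=\frac AB|\pb f|^2,\qquad\square f=g^{p\bar q}\Big(\p_p\log\frac AB\Big)f_{\bar q}.
\]
For $|k|^2H_2$ we have $e^1=k\,d\zeta^1$, $e^2=d\zeta^2$, $A=e^{-\psi}$ and $B=e^{-\psi}D$. The equations follow from \eqref{eq: scalar}.
\end{proof}

\subsection{The comparison metric}
Fix a smooth real function $u_0$ on $W$ with $u_0\circ\gamma=u_0-1$. Solving a linear equation on $M$ for $u-u_0$, we obtain $u$ on $W\times[0,t_*)$ with
\[
\square u=0,\qquad u(0)=u_0,\qquad u\circ\gamma=u-1 .
\]
The function $|\p u|^2_g$ descends to $M$. So Lemma \ref{lem: bochner}(3) gives
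\begin{equation}\label{eq: gradient}
|\p u|_g\le C\qquad\text{on }[0,t_*).
\end{equation}
On $W$ we define
\begin{gather*}
h=e^{-au}|dz_1|^2+e^{-bu}|dz_2|^2,\qquad x_1=|z_1|^2e^{-au},\qquad x_2=|z_2|^2e^{-bu},\\
R=x_1+x_2,\qquad\rho=\log R,\qquad\hat g=h/R .
\end{gather*}
The metric $h$ is adapted, and $b^2R\le h(Z,Z)\le a^2R$. Where $z_1z_2\neq0$, the functions $\phi_i=\log x_i$ and $w=\phi_1-\phi_2$ solve the heat equation. Since $\rho=\phi_2+\log(1+e^w)$,
\begin{equation}\label{eq: rho}
\square\rho=-\frac{x_1x_2}{R^2}|\p w|_g^2,\qquad\p w=\frac{dz_1}{z_1}-\frac{dz_2}{z_2}-(a-b)\p u .
\end{equation}
We have $|dz_1/z_1-dz_2/z_2|^2_{\hat g}=R^2/(x_1x_2)$. By \eqref{eq: gradient} and continuity, it follows that on all of $W$
\begin{equation}\label{eq: rho bound}
|\square\rho|\le2\tr_g\hat g+C .
\end{equation}

\subsection{Long-time existence}

\begin{theo}\label{th: immortal}
On any Hopf surface, the pluriclosed flow with arbitrary initial data exists on $[0,\infty)$.
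\end{theo}
\begin{proof}
Suppose that $t_*<\infty$, and allow constants to depend on $t_*$. For class $0$ the metric $h$ does not descend to $M$, so we use a maximum principle on $W$, with the weight $v=1+u^2$.

Let $N\ge1$, and let $f$ be a smooth function on $W\times[0,t_*)$ such that $v^{-N}f$ is bounded above on each compact time interval. We claim that
\begin{equation}\label{eq: weighted}
\square f\le Cv^N\ \text{ on }[0,t_*)\quad\Longrightarrow\quad f\le C'v^N\ \text{ on }[0,t_*).
\end{equation}
Indeed, by \eqref{eq: gradient} there is $K$ with $\square(e^{Kt}v^n)\ge v^n$ for $n=N,N+1$. Take $C''$ large. For every $\varepsilon>0$, the function $f-C''e^{Kt}v^N-\varepsilon e^{Kt}v^{N+1}$ is a subsolution which is negative at $t=0$. On compact time intervals it tends to $-\infty$ at both ends of $W$, since $u$ is proper. Hence it stays negative, and we let $\varepsilon\to0$.

For $n\in\Z$ we have $u\circ\gamma^n=u-n$ and
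\[
\gamma^n(z)=\left(\alpha^n(z_1+n\mu\alpha^{-1}z_2^m),\ \beta^nz_2\right).
\]
So on a compact subset of $W\times[0,t_*)$, the metrics $(\gamma^n)^*h$ and $h$ are equivalent within a factor $O(1+n^2)$, and $\rho\circ\gamma^n=O(\log(2+|n|))$. The $H_i$ are $\gamma$-invariant. Therefore $\tr_hH_i+\tr_{H_i}h$ and $|\rho|$ are $O(v)$ on compact time intervals.

By Lemma \ref{lem: bochner}(2) and \eqref{eq: weighted}, $\tr_hH_i+\tr_{H_i}h\le Cv$ on $[0,t_*)$. Then \eqref{eq: ratio} gives $\tr_g\hat g\le Cv^2$, and \eqref{eq: rho bound} gives $|\square\rho|\le Cv^2$. Applying \eqref{eq: weighted} to $\pm\rho$, we get $|\rho|\le Cv^2$.

On the set $\{|u(\cdot,t)|\le1\}$ we thus have $C^{-1}\le|z|\le C$, and $H_1,H_2$ are uniformly equivalent to the Euclidean metric. For each $t$ this set projects onto $M$. Hence $C^{-1}H_i(0)\le H_i(t)\le CH_i(0)$ on $M\times[0,t_*)$. By \eqref{eq: ratio}, Lemma \ref{lem: regularity} applies to $H_1\oplus H_2$. So $g(t)$ converges smoothly to a pluriclosed metric as $t\to t_*$, against the maximality of $t_*$.
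\end{proof}

\subsection{Convergence}
Assume now that $\mu=0$. Then $h,x_1,x_2,\rho$ descend to $M$. By Lemma \ref{lem: bochner}(2), \eqref{eq: ratio} and \eqref{eq: rho bound}, for all $t\ge0$,
\begin{equation}\label{eq: uniform}
C^{-1}h\le H_i\le Ch,\qquad C^{-1}\hat g\le g\le C\hat g,\qquad|\square\rho|\le C .
\end{equation}
Let $E_1,E_2\subset M$ be the elliptic curves $\{z_2=0\}$ and $\{z_1=0\}$, and let $M^\circ$ be the complement of their union. On $M^\circ$ we have the proper pluriharmonic function
\[
y=\frac1a\log|z_1|^2-\frac1b\log|z_2|^2=\frac{\phi_1}a-\frac{\phi_2}b ,
\]
which does not depend on $t$. The following estimate rules out long necks.

\begin{prop}\label{prop: osc}
The oscillation of $\rho(\cdot,t)$ on $M$ is bounded uniformly in $t$.
\end{prop}
\begin{proof}
By \eqref{eq: gradient} and \eqref{eq: uniform},
\begin{equation}\label{eq: log gradient}
\Big|z_i\frac{\p u}{\p z_i}\Big|\le C\sqrt{x_i/R}\le C,\qquad i=1,2 .
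\end{equation}
So $\phi_1,\phi_2$ are uniformly Lipschitz for the flat metric $|dz_1/z_1|^2+|dz_2/z_2|^2$ on $M^\circ$. In this metric the level sets of $y$ are mutually isometric $3$-tori. Hence the oscillation of $\phi_1$ and $\phi_2$ on any level set of $y$ is at most $C$.

We claim that, for all $t$,
\begin{equation}\label{eq: two points}
\phi_1(p,t)-\phi_1(q,t)\le C\qquad\text{on}\quad\Omega=\{(p,q)\in M^\circ\times M^\circ:\ y(p)\le y(q)\}.
\end{equation}
We have just proved this on $\p\Omega$. On a compact time interval $\rho$ is bounded, so that
\[
\phi_1=\min(ay,0)+O(1),\qquad\phi_2=\min(-by,0)+O(1),
\]
with errors depending on the interval. This proves \eqref{eq: two points} at $t=0$. It also shows that on such an interval $\phi_1+\phi_2$ is bounded above, and that for $\varepsilon>0$ the function
\[
\phi_1(p,t)-\phi_1(q,t)+\varepsilon(\phi_1+\phi_2)(p,t)+\varepsilon(\phi_1+\phi_2)(q,t)
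\]
tends to $-\infty$ at infinity in $\Omega$. This function solves the heat equation of the product metric $g(t)\oplus g(t)$, so its maximum is attained at $t=0$ or on $\p\Omega$. Letting $\varepsilon\to0$ gives \eqref{eq: two points}, with a constant independent of the interval.

Since $w=by+(1-b/a)\phi_1$ and $a\ge b$, we deduce that
\begin{equation}\label{eq: slope}
w(q)-w(p)\ge b\,(y(q)-y(p))-C\qquad\text{whenever }y(p)\le y(q).
\end{equation}
Fix $t$. Choose $p_0\in M^\circ$ with $w(p_0)=0$, and put $y_0=y(p_0)$ and $r=\phi_1(p_0)=\phi_2(p_0)$. On $\{y=y_0\}$ we have $|\phi_i-r|\le C$. The region $\{y\le y_0\}$ is swept out by the rays $s\mapsto(e^{-s}z_1,z_2)$, $s\ge0$, starting on this level set. Along them $y=y_0-2s/a$, so \eqref{eq: log gradient} and \eqref{eq: slope} give
\[
\Big|\frac{d\phi_2}{ds}\Big|=b\Big|\frac{du}{ds}\Big|\le Ce^{w/2}\le Ce^{-bs/a}.
\]
Thus $|\phi_2-r|\le C$ and $w\le C$ on $\{y\le y_0\}$, and hence $|\rho-r|\le C$ there. In the same way, the rays $(z_1,e^{-s}z_2)$ give $|\phi_1-r|\le C$ and $w\ge-C$ on $\{y\ge y_0\}$. So $|\rho-r|\le C$ on the dense set $M^\circ$.
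\end{proof}

\begin{theo}\label{th: hopf}
Let $\omega_0$ be a pluriclosed metric on a Hopf surface of class $1$, presented as in Section \ref{subsec: hopf}. After a linear change of coordinates commuting with $\gamma$, the following holds. If
\[
\kappa=\frac a{2\pi}\int_{E_1}\omega_0,\qquad\lambda=\frac{ab}\kappa,\qquad\varphi_t(z)=e^{-\lambda t/2}z,
\]
then $\varphi_t^*g(t)$ converges exponentially fast to $\kappa g_{a,b}$, where $g_{a,b}$ is the metric \eqref{eq: soliton}. The limit is a steady soliton.
\end{theo}
\begin{proof}
{\em Step 1: bounds modulo homotheties.} For $r\in\R$ let $\Lambda_r(z)=e^{r/2}z$. Replace $(g,H_i,u)$ by
\begin{equation}\label{eq: rescale}
\left(\Lambda_r^*g,\ e^{-r}\Lambda_r^*H_i,\ u\circ\Lambda_r\right).
\end{equation}
This preserves all the equations and estimates above. It turns $h$ into $e^{-r}\Lambda_r^*h$, and $\rho$ into $\rho\circ\Lambda_r-r$. For fixed $z$, the quantity $\rho$ is a function of $u$ which vanishes at $u=U$ and has derivative in $[-a,-b]$. So
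\begin{equation}\label{eq: u-U}
|u-U|\le|\rho|/b .
\end{equation}
Let $r_j=\max_M\rho(\cdot,j)$. By Proposition \ref{prop: osc}, the bound on $\square\rho$ and the maximum principle, $|\rho-r_j|\le C$ on $[j-1,j+1]$. After \eqref{eq: rescale} with $r=r_j$, by \eqref{eq: u-U} and \eqref{eq: uniform}, the metrics $h,H_1,H_2$ are equivalent on this interval to a fixed metric, uniformly in $j$. Lemma \ref{lem: regularity}, applied to $H_1\oplus H_2\oplus h$, bounds all their derivatives on $[j,j+1]$ uniformly in $j$.

\smallskip
{\em Step 2: the limits of $H_1$ and $H_2$ relative to $h$.} By Lemma \ref{lem: bochner}(1), $\sigma=h^{-1}H_i$ solves \eqref{eq: heat} on $\operatorname{End}T^{1,0}M$ with the metric $H_i^*\otimes h$. By Step 1, Lemma \ref{lem: decay} applies with the automorphisms induced by $\Lambda_{r_j}$. So for $t\ge j$, $\sigma$ is within $Ce^{-\delta j}$ of a holomorphic endomorphism $s_j$.

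By Hartogs' theorem, a holomorphic endomorphism $s$ is a matrix of entire functions with $s(\gamma z)=\gamma s(z)\gamma^{-1}$. Comparing Taylor series, we see that its diagonal entries are constant. We also see that its lower left entry vanishes if $\alpha\neq\beta$, and that all its entries are constant if $\alpha=\beta$. On the other hand, in the $h$-unitary frame $e^{au/2}\p/\p z_1$, $e^{bu/2}\p/\p z_2$, the matrix of $\sigma$ is Hermitian and uniformly positive. It follows that this matrix converges uniformly, at an exponential rate, to a constant positive matrix, which is diagonal if $\alpha\neq\beta$. If $\alpha=\beta$, we diagonalize the limits for $i=1,2$ simultaneously by a linear change of coordinates.

Write $\approx$ for equivalence within a factor $1+Ce^{-\delta t}$. After rescaling $z_1$ and $z_2$ we obtain
\[
H_1\approx a^{-1}e^{-au}|dz_1|^2+b^{-1}e^{-bu}|dz_2|^2,\qquad H_2(Z,Z)\approx q_1x_1+q_2x_2 ,
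\]
with constants $q_i>0$. From now on $h,x_i,\rho,y$ refer to the new coordinates. All the previous estimates hold for them, since $\gamma$ has not changed.

The areas of $E_1$ and $E_2$ are constant along the flow, because $Ric^B$ is closed and $b_2=0$. The integrals of $\ii\,dz_i\wedge d\bar z_i/|z_i|^2$ over $E_1$ and $E_2$ are $2\pi a$ and $2\pi b$. Letting $t\to\infty$, we find $\int_{E_i}\omega_0=2\pi/q_i$. By the Poincar\'e--Lelong formula, $\frac{\ii}{2\pi}\p\pb y=\frac1a[E_2]-\frac1b[E_1]$. Pairing this with the pluriclosed form $\omega_0$ gives $a\int_{E_1}\omega_0=b\int_{E_2}\omega_0$. Hence $q_1=a/\kappa$ and $q_2=b/\kappa$. With $L=ax_1+bx_2$, this means that
\begin{equation}\label{eq: asymptotic}
g\approx\frac\kappa L\left(a^{-1}e^{-au}|dz_1|^2+b^{-1}e^{-bu}|dz_2|^2\right).
\end{equation}

\smallskip
{\em Step 3: the limit of $\rho$.} From $\p\phi_1=\p\rho+\frac{x_2}R\p w$ and $\p\phi_2=\p\rho-\frac{x_1}R\p w$ we get
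\[
ab\,\p y=(b-a)\p\rho+\frac LR\,\p w .
\]
So \eqref{eq: rho} becomes
\[
\square\rho=-\frac{x_1x_2}{L^2}\,\big|ab\,\p y+(a-b)\p\rho\big|_g^2 .
\]
Now $ab\,\p y=b\,dz_1/z_1-a\,dz_2/z_2$, and \eqref{eq: asymptotic} gives
\[
|ab\,\p y|^2_g\approx\frac L\kappa\Big(\frac{ab^2}{x_1}+\frac{a^2b}{x_2}\Big)=\lambda\frac{L^2}{x_1x_2}.
\]
Define a real vector field $V$ by its action on real functions,
\[
V(f)=(a-b)\frac{x_1x_2}{L^2}\re\big\langle2ab\,\p y+(a-b)\p\rho,\ \p f\big\rangle_g .
\]
It is smooth on $M$, because $x_1x_2\,\p y$ is, and $|V|_g\le C$ by Step 1. The function $\tilde\rho=\rho+\lambda t$ then satisfies
\[
(\square+V)\tilde\rho=O(e^{-\delta t}).
\]
On $[j,j+1]$, $\tilde\rho$ differs by $O(e^{-\delta j})$ from the solution of $(\square+V)f=0$ with the same value at time $j$. After pulling back by $\Lambda_{r_j}$, this operator is uniformly parabolic with bounded coefficients on the fixed compact manifold $M$. The Harnack inequality \cite{Li} thus gives $\theta<1$, independent of $j$, with
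\[
\osc\tilde\rho(j+1)\le\theta\,\osc\tilde\rho(j)+Ce^{-\delta j}.
\]
So the oscillation decays exponentially. By the maximum principle, for $t\ge j$ the values of $\tilde\rho$ stay within $Ce^{-\delta j}$ of the range of $\tilde\rho(j)$. Hence $\tilde\rho=r_\infty+O(e^{-\delta t})$ for a constant $r_\infty$.

\smallskip
{\em Step 4: conclusion.} At time $t$, apply \eqref{eq: rescale} with $r=r_\infty-\lambda t$. Then \eqref{eq: u-U} gives $|u-U|\le Ce^{-\delta t}$, and \eqref{eq: asymptotic} gives
\[
\Lambda^*_{r_\infty-\lambda t}\,g(t)\approx\kappa g_{a,b}.
\]
For $t\in[j,j+1]$ the difference $r_\infty-\lambda t-r_j$ is uniformly bounded. So by Step 1 these metrics are bounded in every $C^k$, and by interpolation they converge exponentially fast. A last homothety of the coordinates absorbs $r_\infty$.

The limit is pluriclosed. For fixed $s$, the family $t\mapsto\varphi_s^*g(s+t)$ solves the flow, and as $s\to\infty$ it converges smoothly to $t\mapsto\varphi_{-t}^*(\kappa g_{a,b})$. So the latter solves the flow too, and $\kappa g_{a,b}$ is a steady soliton.
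\end{proof}

\section{Bismut Hermitian Einstein metrics and steady solitons}\label{sec: BHE}

Theorem \ref{th: flat} extends the rigidity statement \cite[Corollary 5.1]{Ba} to arbitrary fundamental groups and to solitons.

\begin{cor}
On a compact complex manifold admitting a Bismut flat metric, every steady soliton, and in particular every Bismut Hermitian Einstein metric, is Bismut flat. Each Aeppli class of pluriclosed metrics contains exactly one such metric up to automorphisms.
\end{cor}
\begin{proof}
Along the flow of a steady soliton, the maximum of the norm of the Bismut curvature is constant. By Theorem \ref{th: flat} it tends to zero. The second assertion is then part of that theorem.
\end{proof}

On a compact manifold, steady solitons are of gradient type by the monotonicity formula of \cite{ST13}, so the results of \cite{St19,ZZ} apply to them. In particular, by \cite[Theorem 1.2]{ZZ}, $g_{a,b}$ is the soliton of \cite{St19} up to scaling and biholomorphisms. Neither its existence nor its uniqueness was used in Section \ref{sec: hopf}.

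\begin{cor}\label{cor: surfaces}
Let $(M,J)$ be a compact complex surface admitting a steady soliton. For any pluriclosed metric $\omega_0$, the pluriclosed flow exists on $[0,\infty)$. After pulling back by a one-parameter group of biholomorphisms, it converges exponentially fast to a steady soliton.
\end{cor}
\begin{proof}
By \cite[Theorem 1.1]{St19} and \cite[Theorem 1.1]{ZZ}, either $M$ is a Hopf surface of class $1$, or it carries a Ricci-flat K\"ahler metric. In the first case we apply Theorem \ref{th: hopf}. In the second we apply \cite[Theorem 1.3]{St26}: on a compact K\"ahler manifold with $c_1=0$, the flow from any pluriclosed metric exists for all time and converges exponentially to a Ricci-flat K\"ahler metric.
\end{proof}

\end{document}
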